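\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\FL}{\mathcal F\ell}\newcommand{\Tc}{\mathcal T}
\newcommand{\Sc}{\mathcal S}\newcommand{\Ec}{\mathcal E}
\newcommand{\Rc}{\mathcal R}\newcommand{\Mc}{\mathcal M}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\px}{\partial_x}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{On the global solvability and the generic blow-up\\ of the complex KdV equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

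\begin{abstract}
We solve the KdV equation on the circle for all times and all complex valued initial data of mean zero, in a scale of spaces containing $H^{-1/2}$ and the space of pseudomeasures. The solution is $u=-2\px^2\log\tau$, where the line spanned by $\tau(t,\cdot)$ is an entire function of the initial datum. It blows up exactly when $\tau$ acquires a zero. For smooth data it continues beyond blow-up, with at most finitely many double poles at each time. We prove that blow-up occurs for an open and dense set of data, and we find the sharp lifespan $\varepsilon^{-2}\log(1/\varepsilon)$, with its constant, for generic data of size $\varepsilon$. The regularity threshold $s=-1/2$ is optimal.
\end{abstract}

\section{Introduction}

This paper is about the Korteweg--de Vries equation on $\T=\R/\Z$,
\begin{equation}\label{kdv}
 \partial_tu=-\px^3u+6u\px u,\qquad u(0)=q,
\end{equation}
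with \emph{complex valued} initial data. For real data, global wellposedness is known in $H^{-1}$ \cite{KT} and in the space of pseudomeasures \cite{KM}. Both proofs use Birkhoff coordinates, which are analytic on a complex neighborhood of the real phase space. Away from the real subspace the conservation laws control no norm, and examples of blow-up have long been known \cite{Bi3,BW}. We ask how far the solution map continues into the complex phase space, what its singularities are, and which solutions meet them.

Let $e_m(x)=e^{2\pi imx}$ and $\w m=1+|m|$. The Fourier Lebesgue space $\FL^{s,p}$ consists of the complex distributions $q=\sum q_me_m$ with
\[
 \|q\|_{s,p}=\|(\w m^sq_m)_{m\in\Z}\|_{\ell^p}<\infty .
\]
A subscript $0$ indicates mean zero. We call $(s,p)$ \emph{admissible} if
\[
 2\le p<\infty,\ s\ge-1/2,\qquad\text{or}\qquad p=\infty,\ s>-1/2 .
\]
This includes $H^s=\FL^{s,2}$ for $s\ge-1/2$ and the pseudomeasures $\FL^{0,\infty}$. For a compact interval $J$, $C(J,\FL^{s,p})$ is the space of continuous curves with the supremum norm. If $p=\infty$, continuity of curves refers to the weak* topology.

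A potential $u\in\FL_0^{s,p}$ is recovered from the complex line spanned by
\[
 \Ec(u)=\exp\big(-\tfrac12\px^{-2}u\big)\in\FL^{s+2,p}
\]
through $u=-2\px^2\log\Ec(u)$. We write $[\tau]$ for the line spanned by $\tau\ne0$ and $\mathbb P(E)$ for the space of lines in $E$. Our main result says that, in terms of these lines, the KdV flow has no singularities.

\begin{thm}\label{main}
For any admissible $(s,p)$ there is a map $\Tc\colon\R\times\FL_0^{s,p}\to\mathbb P(\FL^{s+2,p})$ with $\Tc(0,q)=[\Ec(q)]$ and the following properties.
\begin{enumerate}
\item[(i)] For any $T>0$, every point of $\FL_0^{s,p}$ has a neighborhood $V$ with an analytic map $\tau\colon V\to C([-T,T],\FL^{s+2,p})$ so that $\Tc(t,q)=[\tau(t,\cdot\,;q)]$. In particular, $\Tc(t,\cdot)$ is analytic on all of $\FL_0^{s,p}$.
\item[(ii)] If $q$ is smooth, then $\tau$ can be chosen smooth in $(t,x)$, and $u=-2\px^2\log\tau$ solves \eqref{kdv} on the set $\{\tau\ne0\}$.
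\item[(iii)] For all $t$ and $q$, the zero set of $\tau(t,\cdot\,;q)$ is nowhere dense. If $q$ is smooth it is finite, and near each zero $x_0$ there is an integer $d\ge1$ with
\[
 u(t,x)=\frac{d(d+1)}{(x-x_0)^2}+O(1).
\]
\end{enumerate}
The maps $\Tc$ for different admissible pairs agree wherever both are defined.
\end{thm}

Let $(T_-(q),T_+(q))$ be the largest open interval around $0$ on which $\Tc(t,q)$ has no zeros on $\T$. On it we set $\Sc(t,q)=-2\px^2\log\tau(t,\cdot\,;q)$. These objects do not depend on $(s,p)$.

\begin{thm}\label{wp}
Let $(s,p)$ be admissible and $q\in\FL_0^{s,p}$. For any compact interval $J\subset(T_-(q),T_+(q))$, $\Sc$ maps a neighborhood of $q$ analytically into $C(J,\FL_0^{s,p})$. If $q$ is smooth, $\Sc(\cdot,q)$ is the unique maximal smooth solution of \eqref{kdv}. If $T_\pm(q)$ is finite, then $\|\Sc(t,q)\|_{H^{-1}}\to\infty$ as $t\to T_\pm(q)$.
\end{thm}

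\begin{rem}
For real $q$, $\Sc(\cdot,q)$ is a limit of real smooth solutions. It is therefore the solution of \cite{KT}, and $T_\pm(q)=\pm\infty$. Thus the flow of \cite{KM} on real pseudomeasures is real analytic in the norm topology. The mean zero condition is natural: a real mean is removed by a Galilean transformation, whereas a nonreal mean makes already the linearization at a constant illposed.
\end{rem}

Real data turn out to be exceptional.

\begin{thm}\label{generic}
The set of data $q$ for which both $T_+(q)$ and $T_-(q)$ are finite contains an open and dense subset of $C_0^\infty(\T,\C)$, and of $\FL_0^{s,p}$ for every admissible pair with $p<\infty$.
\end{thm}

For small data the criterion and the lifespan are explicit.

\begin{thm}\label{small}
Let $\phi\in L_0^2(\T,\C)$. Suppose that $\kappa=\max_{n\ge1}\frac3{\pi n}|\Im(\phi_n\phi_{-n})|$ is positive and attained at only one $n$. Then
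\[
 T_\pm(\varepsilon\phi)=\pm\frac{\log(1/\varepsilon)+O(1)}{\kappa\,\varepsilon^2},\qquad\varepsilon\downarrow0 .
\]
\end{thm}

For example, the solution with datum $\varepsilon e^{i\pi/4}\cos2\pi x$ blows up at time $\sim\frac{4\pi}3\varepsilon^{-2}\log(1/\varepsilon)$. Rescaling it shows that the threshold $s=-1/2$ cannot be lowered, in contrast with the real case.

\begin{cor}\label{sharp}
There are trigonometric polynomials $q^{(n)}$ of mean zero with $T_\pm(q^{(n)})\to0$ and $\|q^{(n)}\|_{s,p}\to0$ for all $s<-1/2$ and all $p$.
\end{cor}

We do not know whether the data with global solutions form a null set, nor whether Theorem~\ref{generic} holds in the norm topology for $p=\infty$.

\emph{Method of proof.}
We write the KdV vector field as a contour integral of products of Floquet solutions of $-\px^2+q$, over a large circle in the quasimomentum plane. Shrinking the contour splits it into two commuting parts. The high frequency part is unbounded only through terms $(2\pi n)^3X_n$, where the vector field $X_n$ has a $2\pi$-periodic flow. After reducing $(2\pi n)^3t$ modulo $2\pi$, its time-$t$ map becomes the time-one map of a small analytic vector field (Section~\ref{s:spec}). The low frequency part is integrated by a Fredholm determinant (Section~\ref{s:det}), and all singularities come from its zeros. Neither step uses selfadjointness or Birkhoff coordinates. For Theorems~\ref{generic} and \ref{small} we show that the winding number of $\tau(t,\cdot)$ changes, which forces a zero and is stable under perturbations.

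\emph{Related results.}
The local theories of \cite{Bo1,KPV,CKSTT} in $H^s$, $s\ge-1/2$, are contraction arguments and apply to complex data of mean zero. Global results for real data in Fourier Lebesgue spaces are in \cite{Bo2,KMMT,KM,KM2}. For the line see \cite{KV,CCR}.

The closest earlier work on the complex periodic problem is that of Birnir \cite{Bi1,Bi2,Bi3}. He studied it by inverse spectral and theta function methods, and showed by example that a solution can develop a double pole and exist beyond that time. Further blow-up solutions are given in \cite{BW,Li}. Meromorphic continuation is known for the Segal--Wilson class \cite{SW}, which contains the finite gap solutions, and for solutions that are locally holomorphic in $(t,x)$ \cite{Do}. All these data are analytic. For real smooth data there are the theta functions of \cite{MT}, the Riemann--Hilbert problem of \cite{MN}, and the tau functions of \cite{Ko,KKZ}. We know of no earlier global result for general complex data, even smooth ones.

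Several of our tools are borrowed. The kernel in Section~\ref{s:det} is the Cauchy--Baker--Akhiezer kernel of \cite{GO} (see also \cite{GN}), and the algebra used with it is that of the dressing method \cite{Ma,SW}. The expansion of the cube of the quasimomentum at the gaps appears in \cite{KK}. Approximating KdV by flows generated by the diagonal Green's function is the idea of \cite{KV}. The reduction in Lemma~\ref{floq} is a variant of the one in \cite{Po,KM}.

\emph{Notation.}
Analytic means complex analytic. We use freely that a locally bounded map into one of our spaces is analytic if its Fourier coefficients are. The multiplier $\px^{-1}$ annihilates constants, and a prime denotes $\px$. Circles are oriented counterclockwise. For admissible $(s,p)$, $\FL^{s+2,p}$ is a Banach algebra contained in $C(\T)$. By the Wiener--L\'evy theorem, the logarithm is locally analytic on its zero free elements of winding number $0$.

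\section{Spectral theory}\label{s:spec}

\subsection{Setup}

In Sections~\ref{s:spec} and \ref{s:det} the pair $(s,p)$ is \emph{basic}: either $s=-1/2$ and $2\le p<\infty$, or $-1/2<s<0$ and $p=\infty$. We write $\|\cdot\|=\|\cdot\|_{s,p}$ and
\[
 \alpha=s+\tfrac12+\tfrac1p\in(0,\tfrac12],\qquad\epsilon=\tfrac12\min(\alpha/4,-s).
\]
Then $H^s\subset\FL^{s,p}\subset H^{-1+\delta}$ for $\delta<\alpha$. Constants $C$ depend only on $(s,p)$. For $n\ge1$ put
\[
 \beta_n^2=\beta_n(q)^2=\sum_j\frac{|q_j|^2}{\w j\w{|j|-n}} .
\]

\begin{lem}\label{beta}
One has $\beta_n\to0$, $\|(\beta_n^2)_n\|_{\ell^p}\le C\|q\|^2$, and $\sum_nn^{-1+3\alpha/2}\beta_n^2\le C\|q\|^2$.
\end{lem}

\begin{proof}
If $p<\infty$, the first two claims follow from Young's inequality $\ell^{p/2}*\ell^{p'}\subset\ell^p$. If $p=\infty$, they follow from $\beta_n^2\le\|q\|^2\sum_j\w j^{-2\alpha}\w{|j|-n}^{-1}$. For the third, use
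\[
 \sum_nn^{-1+3\alpha/2}\w{|j|-n}^{-1}\le C\w j^{-1+3\alpha/2}\log(2+|j|)
\]
and the embedding into $H^{-1+\delta}$ with $3\alpha/4<\delta<\alpha$.
\end{proof}

For $N\ge1$ define
\[
 |q|_N=\sup_{n\ge N}\beta_n(q)+N^{-\epsilon}\|q\|,\qquad U_N=\{q\in\FL_0^{s,p}:|q|_N<c_0\},
\]
where $c_0$ is a small constant independent of $N$. The norm $|\cdot|_N$ is equivalent to $\|\cdot\|$ and monotone in the moduli $|q_j|$. Moreover $|q|_N\le C\|q\|$, and $|q|_N\to0$ as $N\to\infty$. In the plane of the quasimomentum $k$ we use
\[
 \Omega_N=\{|k|>N-\tfrac12,\ |k\pm n|>\tfrac18n^{-1/2}\ \text{for all }n\ge N\}
\]
and the circles $\Gamma_n=\{|k-n|=\frac14n^{-1/2}\}$ and $\Xi_n=\{|k|=n+\frac12\}$, $n\ge N$.

\subsection{Floquet solutions}

Given $n\ge1$, let $w_m=\w m\w{m+n}$, $\|\eta\|_n^2=\sum w_m|\eta_m|^2$, and $\ell_n=(\log(2n)/n)^{1/2}$. Since $\sum_m1/w_m\le C\ell_n^2$, we have $\|\eta\|_{0,1}\le C\ell_n\|\eta\|_n$.

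\begin{lem}\label{floq}
Let $c_0$ be small, $q\in U_N$, and $k\in\Omega_N$. There is exactly one $\lambda=\pi^2k^2+\mu$ with $|\mu|\le|k|^{1/2}$ for which $-\psi''+q\psi=\lambda\psi$ has a nonzero solution $\psi=e^{i\pi kx}\varphi$ with $\varphi\in H^1(\T)$. This solution is unique up to a factor and can be normalized by $\varphi_0=1$. The maps $\lambda$ and $\varphi\in\FL^{s+2,p}$ are analytic in $(k,q)$, they are bounded on $U_N$ locally uniformly in $k$, and $\lambda(-k)=\lambda(k)$.

Suppose $\Re k\ge0$, and let $n\ge N$ be an integer nearest to $|k|$. Then $\varphi=1+\zeta e_{-n}+\eta$ with $\eta_0=\eta_{-n}=0$, and
\begin{gather}
 |\mu|\le C\beta_n^2(1+|k-n|^{-1}),\qquad|\zeta|\le Cn^{-1/2}(|q_{-n}|+\beta_n^2)\le C\beta_n,\label{est1}\\
 \|\eta\|_n\le C\beta_n,\qquad\|\eta-J(q+\zeta e_{-n}q)\|_n\le C\ell_n\beta_n^2 ,\label{est2}
\end{gather}
where $J$ is a Fourier multiplier with symbol bounded by $C/w_m$. The same holds for $-k$ with the signs of all Fourier indices reversed.
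\end{lem}

\begin{proof}
Put $d_m=4\pi^2m(m+k)$. For $m\ne0,-n$ one has $|m+k|\ge\frac12|m+n|$, hence $|d_m|\ge cw_m$. Also $|d_m|\ge4n^{1/2}\ge2|\mu|$ for all $m\neq0$. Let $J$ have symbol $-(d_m-\mu)^{-1}$ for $m\ne0,-n$, and $0$ otherwise. For $\varphi=\varphi_0+\zeta e_{-n}+\eta$ the equation reads
\begin{gather}
 \eta=J(\varphi_0q+\zeta e_{-n}q+q\eta),\qquad(d_{-n}-\mu)\zeta=-\varphi_0q_{-n}-(q\eta)_{-n},\label{Q}\\
 \mu\varphi_0=\zeta q_n+(q\eta)_0 .\label{P}
\end{gather}
The definition of $\beta_n$ and the Cauchy--Schwarz inequality give
\[
 \|Jq\|_n+\|J(e_{-n}q)\|_n+n^{-1/2}|q_{\pm n}|\le C\beta_n,\qquad|(q\eta)_0|+|(q\eta)_{-n}|\le C\beta_n\|\eta\|_n .
\]
We claim that also
\begin{equation}\label{HS}
 \|J(q\eta)\|_n\le C\ell_n\beta_n\|\eta\|_n .
\end{equation}
With $\delta_l=1+\operatorname{dist}(l,\{0,-n\})$, the weight $w_l$ is comparable to $\delta_l(n+\delta_l)$. Likewise $\w j\w{|j|-n}$ is comparable to $\delta(n+\delta)$, where $\delta=1+\operatorname{dist}(j,\{0,\pm n\})\le\delta_l+\delta_{l+j}$. Hence $\max(w_l,w_{l+j})\ge c\w j\w{|j|-n}$, and
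\[
 \sum_{j,l}\frac{|q_j|^2}{w_lw_{l+j}}\le C\beta_n^2\sum_l\frac1{w_l}\le C\ell_n^2\beta_n^2 .
\]
Up to a constant, the left side bounds the squared Hilbert--Schmidt norm of $\eta\mapsto J(q\eta)$. This proves \eqref{HS}.

For small $c_0$, \eqref{Q} therefore has a unique solution $(\zeta,\eta)$ for each $\mu$ and $\varphi_0$. It vanishes if $\varphi_0=0$. For $\varphi_0=1$ it satisfies \eqref{est2} and $|\zeta|\le C(n|k-n|)^{-1}(|q_{-n}|+\beta_n^2)$. The right side of \eqref{P} is then analytic in $\mu$ and bounded by $C\beta_n^2(1+|k-n|^{-1})<|k|^{1/2}$. By Rouch\'e's theorem \eqref{P} has exactly one root $\mu$, and it is simple. This gives existence, uniqueness, \eqref{est1}, and analyticity with values in $H^1$. The operators for $k$ and $-k$ are transposes of each other, so $\lambda$ is even.

Finally, $q\varphi\in H^{-1+\alpha/2}$, so the equation gives $\varphi\in H^{1+\alpha/2}\subset\FL^{1/2,1}$. Then $q\varphi\in\FL^{s,p}$ and $\varphi\in\FL^{s+2,p}$, with the stated bounds.
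\end{proof}

By the lemma, $\int_0^1\varphi(k)\varphi(-k)\,dx=1+O(\beta_n^2)$. We define
\[
 \psi^*(k)=\frac{\psi(-k)}{\int_0^1\varphi(k)\varphi(-k)\,dx},\qquad\rho(k)=\psi(k)\psi^*(k).
\]
The function $\rho$ is $1$-periodic in $x$, even in $k$, of mean $1$, and $|\rho|\le C$. By first order perturbation theory it is the $L^2$-gradient of $\lambda(k)$. For smooth $q$, being a product of two solutions, it satisfies
\begin{equation}\label{lenard}
 \lambda\rho'=\Rc\rho,\qquad\Rc=-\tfrac14\px^3+q\px+\tfrac12q' .
\end{equation}

\subsection{Commuting vector fields}

For $M,n\ge N$ define analytic vector fields on $U_N$ by
\[
 Z_M=-4\pi^3i\oint_{\Xi_M}k^3\rho'\,dk,\qquad X_n=-i\oint_{\Gamma_n}\rho'\,dk .
\]

\begin{lem}\label{fields}
Let $p<\infty$.
\begin{enumerate}
\item[(i)] The vector fields $\rho'(k)$, $k\in\Omega_N$, commute.
\item[(ii)] $\oint_{\Gamma_n}(k-n)\rho'\,dk=0$ for $n\ge N$.
\item[(iii)] As $M\to\infty$, $Z_M(q)\to-q'''+6qq'$ in $H^{-7}$, uniformly on subsets of $U_N$ that are bounded in $C^\infty$.
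\end{enumerate}
\end{lem}

\begin{proof}
(i) The field $\rho'(k)$ is Hamiltonian, with Hamiltonian $\lambda(k)$. As $\Rc$ is skew, \eqref{lenard} gives $(\lambda(k)-\lambda(l))\int_0^1\rho(k)\rho'(l)\,dx=0$. So the Poisson brackets vanish for smooth $q$, and by density on $U_N$.

(ii) Let $\Delta$ be the Hill discriminant, so that $\Delta(\lambda(k))=2\cos\pi k$. For $|k-n|<1/2$, $(k-n)^2$ is an analytic function of $\cos\pi k$. For small $q$ it is thus an analytic function of $\lambda$ inside the loop $\lambda(\Gamma_n)$. Hence $\oint(k-n)\lambda\,dk=-\frac12\oint(k-n)^2d\lambda=0$. This identity extends analytically to $U_N$, and we take its gradient.

(iii) Iterating $\rho=1+\lambda^{-1}\px^{-1}\Rc\rho$ and using $|\rho|\le C$ gives, in $H^{-7}$,
\[
 \rho'=\frac{q'}{2\lambda}+\frac{-q'''+6qq'}{8\lambda^2}+O(\lambda^{-3}).
\]
By \eqref{est1}, $\mu\to0$ on $\Xi_M$. Therefore $\oint k^3\lambda^{-1}dk\to0$ and $\oint k^3\lambda^{-2}dk\to2i/\pi^3$.
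\end{proof}

Since $\rho$ is even, Cauchy's theorem and (ii) yield
\begin{equation}\label{split}
 Z_M-Z_N=\sum_{N<n\le M}\Big((2\pi n)^3X_n-8\pi^3i\oint_{\Gamma_n}\big(3n(k-n)^2+(k-n)^3\big)\rho'\,dk\Big).
\end{equation}
The radius of $\Gamma_n$ is chosen so that the polynomial in the last integral is bounded uniformly in $n$.

\subsection{High frequencies}

For a bounded continuous function $f$ on $\bigcup_{n>N}\Gamma_n$ set
\[
 X_f=\sum_{n>N}\oint_{\Gamma_n}f\rho'\,dk .
\]

\begin{prop}\label{high}
$X_f$ is an analytic vector field on $U_N$, and $|X_f(q)|_N\le C_1\|f\|_\infty|q|_N$ with $C_1$ independent of $N$. If $p<\infty$, the series converges in norm.
\end{prop}

\begin{proof}
We show that
\begin{equation}\label{maj}
 \sum_{n>N}\oint_{\Gamma_n}|(\rho')_j|\,|dk|\le C|q_j|+r_j,\qquad\|r\|\le CN^{-2\epsilon}\|q\|^2 .
\end{equation}
This implies all claims, because $|r|_N\le C\|r\|\le C|q|_N^2$.

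The length of $\Gamma_n$ is $Cn^{-1/2}$, and $\rho$ is a bounded multiple of $\varphi(k)\varphi(-k)$. With $\varphi(-k)=1+\tilde\zeta e_n+\tilde\eta$, this product is a constant plus
\[
 (\zeta e_{-n}+\tilde\zeta e_n)+(1+\tilde\zeta e_n)\eta+(1+\zeta e_{-n})\tilde\eta+\eta\tilde\eta .
\]
The second and third terms are symmetric, so we omit the third.

By \eqref{est1}, the first term contributes at most $C(|q_j|+\beta_{|j|}^2)$ to \eqref{maj}, and only for $|j|>N$. By Lemma~\ref{beta} the norm of $(\beta_{|j|}^2)_{|j|>N}$ is at most $CN^s\|q\|^2$.

Write $\eta=\eta^1+\eta^2$ with $\eta^1=J(q+\zeta e_{-n}q)$. The $j$th Fourier coefficient of $\px((1+\tilde\zeta e_n)\eta^1)$ is bounded by
\[
 C\sum_\pm\frac{|q_j|+\beta_n|q_{j\pm n}|}{\w{j\pm n}} .
\]
As $\sum_nn^{-1/2}\w{j\pm n}^{-1}\le C$, the first part contributes $C|q_j|$. The second part contributes a convolution of $(n^{-1/2}\beta_n)_{n>N}$ with $(|q_l|/\w l)_l$, up to reflection. In $\ell^2$ with weight $\w\cdot^{\alpha/2}$ these sequences have norms at most $CN^{-\alpha/4}\|q\|$ and $C\|q\|$. So their convolution is at most $C\w j^{-\alpha/2}N^{-\alpha/4}\|q\|^2$. This is acceptable, since $s+1/p\le0$.

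It remains to treat $(1+\tilde\zeta e_n)\eta^2$ and $\eta\tilde\eta$. As $0\le2s+1\le1$,
\[
 \w m^{2s+2}+\w{m+n}^{2s+2}\le Cn^{2s+1}w_m .
\]
Together with \eqref{est2} and $\|\eta\|_{0,1}+\|\tilde\eta\|_{0,1}\le C\ell_n\beta_n$, this bounds both terms in $H^{s+1}$ by $Cn^{s+1/2}\ell_n\beta_n^2$. Since $s+\frac12\le\alpha$, their contribution to $r$ has norm at most
\[
 C\sum_{n>N}n^{-1+\alpha}(\log2n)^{1/2}\beta_n^2\le CN^{-\alpha/4}\|q\|^2 .\qedhere
\]
\end{proof}

For $a>0$ let $V_{N,a}=\{q:|q|_N<\frac12c_0e^{-C_1a}\}$. This set is open, convex, and invariant under translations and under multiplication by scalars of modulus at most one. It contains any given $q$ once $N$ is large.

\begin{cor}\label{E}
For $\|f\|_\infty<a$ the time-one map $E_f\colon V_{N,a}\to\frac12U_N$ of $X_f$ exists, is analytic in $(f,q)$, fixes $0$, and commutes with translations. If $p<\infty$, then:
\begin{enumerate}
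\item[(i)] $E_{f^M}(q)\to E_f(q)$, where $f^M$ is $f$ set to zero on $\Gamma_n$ for $n>M$;
\item[(ii)] $\partial_\sigma E_{f+\sigma g}=X_g\circ E_{f+\sigma g}$ if $f$ and $g$ vanish on all but finitely many circles.
\end{enumerate}
\end{cor}

\begin{proof}
By Cauchy's estimate the fields $X_f$ are uniformly Lipschitz on $\frac12U_N$. Gronwall's inequality and Proposition~\ref{high} give existence and (i). Item (ii) follows from Lemma~\ref{fields}(i).
\end{proof}

\section{Fredholm determinants}\label{s:det}

\subsection{Definition}

Let $q\in U_N$, and let $\Gamma$ be $\Xi_N$ or one of the $\Gamma_n$, $n\ge N$. For $k,l$ near $\Gamma$ put
\[
 G_x(k,l)=\frac{\psi(k)\psi^{*\prime}(l)-\psi'(k)\psi^*(l)}{\lambda(k)-\lambda(l)},\qquad
 K_x(k,l)=e^{-i\pi(k-l)x}G_x(k,l)-\frac1{i\pi(k-l)} .
\]
The differential equation gives $\px G_x=\psi(k)\psi^*(l)$, and $K_x$ is $1$-periodic in $x$.

\begin{lem}\label{K}
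$K$ is analytic in $(k,l,q)$ with values in $\FL^{s+2,p}$, and bounded on $U_N$. It vanishes for $q=0$.
\end{lem}

\begin{proof}
Put $n=N$ if $\Gamma=\Xi_N$. As a function of $k^2$, $\mu$ is bounded by $Cc_0^2n^{1/2}$ on a neighborhood of width $cn^{1/2}$ of the image of $\Gamma$. By Cauchy's estimate, $|\mu(k)-\mu(l)|\le|k^2-l^2|$ near $\Gamma$ if $c_0$ is small. So $G$ has at most simple poles, at $l=\pm k$. At $l=-k$ its numerator vanishes. Moreover
\[
 (e^{i\pi(k-l)}-1)G_x=G_{x+1}-G_x=\int_x^{x+1}\psi(k)\psi^*(l)\,dy,
\]
and the right side equals $1$ at $l=k$. Hence $K$ is analytic with values in $L^2(\T)$. Finally, $(\px+i\pi(k-l))K=e^{-i\pi(k-l)x}\psi(k)\psi^*(l)-1$ lies in $\FL^{s+2,p}$.
\end{proof}

On $L^2(\Gamma)$ we use the bilinear form $(a|b)=-\frac12\oint_\Gamma ab\,dk$. Kernels and transposes refer to this form, and $(a\otimes b)c=(b|c)a$. The kernel $1/(i\pi(k-l))$, with $k$ approaching $\Gamma$ from inside, defines the Cauchy projection $P$ onto the functions analytic inside $\Gamma$. With the same convention, $G_x$ defines the operator $\Pi_x=e^{i\pi kx}(P+K_x)e^{-i\pi kx}$. Let $\Lambda$ be multiplication by $\lambda(k)$. Then
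\begin{equation}\label{alg}
 \Pi'=\psi\otimes\psi^*,\qquad[\Lambda,\Pi]=\psi\otimes\psi^{*\prime}-\psi'\otimes\psi^*,\qquad\Pi_{x+1}=e^{i\pi k}\Pi_xe^{-i\pi k}.
\end{equation}
For nonsmooth $q$ the second identity holds for almost every $x$.

Let $f(k)$ be a polynomial and $h=e^f-1$. The operator $I+hP$ has the inverse $I+(e^{-f}-1)P$. We define
\begin{equation}\label{D}
 D_f(x;q)=\det\big(I+hK_x(I+hP)^{-1}\big).
\end{equation}
The kernel of $hK(I+hP)^{-1}$ is smooth on $\Gamma\times\Gamma$ with values in the algebra $\FL^{s+2,p}$. Its matrix entries $a_{ij}$ in the Fourier basis of $L^2(\Gamma)$ are therefore absolutely summable in this algebra. The expansion of \eqref{D} in principal minors is dominated by $\prod_i(1+\sum_j\|a_{ij}\|_{s+2,p})$. Consequently
\[
 \C\times U_N\to\FL^{s+2,p},\qquad(\sigma,q)\mapsto D_{\sigma f}(\cdot\,;q),
\]
is analytic, and bounded for bounded $\sigma$. It commutes with translations. Also $D_f=1$ if $q=0$ or $h=0$.

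The operators $A=I+\Pi h$ and $B=I+h\Pi$ are Fredholm of index zero. They are invertible exactly where $D_f(x)\ne0$.

\subsection{Dressing}

\begin{prop}\label{dress}
Let $q\in U_N$ be smooth. Suppose that for all $\sigma$ in an interval containing $0$, $D_{\sigma f}$ has no zeros and $q^\sigma=q-2\px^2\log D_{\sigma f}$ lies in $U_N$. Then $q^\sigma$ is the integral curve through $q$ of the vector field $\oint_\Gamma f\rho'\,dk$.
\end{prop}

\begin{proof}
Let $h=e^{\sigma f}-1$, $D=D_{\sigma f}$, $\tilde\psi=A^{-1}\psi$, and $\tilde\psi^*=(B^{T})^{-1}\psi^*$. The operator $A$ differs by a smoothing operator from $I+Ph$, which is invertible on every Sobolev space on $\Gamma$. So $A^{-1}$ preserves smoothness in $k$, and the same is true of $(B^T)^{-1}$.

\emph{Step 1: the logarithmic derivative.} We have $D=\det(BQ)$ with $Q=I+(e^{-\sigma f}-1)e^{i\pi kx}Pe^{-i\pi kx}$. By Cauchy's theorem, $\operatorname{tr}(Q^{-1}Q')=(1|1-e^{\sigma f})=0$. Using $B^{-1}h=hA^{-1}$ we get
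\begin{equation}\label{xi}
 \xi:=\px\log D=\operatorname{tr}(B^{-1}B')=(h\psi^*|\tilde\psi).
\end{equation}

\emph{Step 2: the new Floquet solutions.} Differentiating $A\tilde\psi=\psi$ twice and using \eqref{alg}, we find $A\tilde\psi'=\psi'-\xi\psi$ and
\begin{align*}
 A\tilde\psi''&=\psi''-\xi'\psi-\xi\psi'-(h\psi^*|\tilde\psi')\psi,\\
 A\Lambda\tilde\psi&=\Lambda\psi+\xi\psi'-(h\psi^{*\prime}|\tilde\psi)\psi .
\end{align*}
The sum of the right sides is $(q-2\xi')\psi$. Hence
\begin{equation}\label{new}
 -\tilde\psi''+q^\sigma\tilde\psi=\lambda\tilde\psi .
\end{equation}
The operator $\Pi^T$ satisfies the first two identities in \eqref{alg} with $\psi$ and $\psi^*$ exchanged, and $(h\psi|\tilde\psi^*)=\xi$. So $\tilde\psi^*$ also solves \eqref{new}. By the last identity in \eqref{alg}, $\tilde\psi$ and $\tilde\psi^*$ have the Floquet multipliers $e^{i\pi k}$ and $e^{-i\pi k}$.

\emph{Step 3: normalization.} The operator $\tilde\Pi=A^{-1}\Pi=\Pi B^{-1}$ satisfies $\tilde\Pi'=A^{-1}\Pi'B^{-1}=\tilde\psi\otimes\tilde\psi^*$. Thus
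\[
 \int_0^1\tilde\psi\otimes\tilde\psi^*\,dx=e^{i\pi k}\tilde\Pi_0e^{-i\pi k}-\tilde\Pi_0 .
\]
Since $Ae^{-\sigma f}P-\Pi$ has a smooth kernel, so does $\tilde\Pi-e^{-\sigma f}P$. Evaluating the kernels on the diagonal gives $\int_0^1\tilde\psi\tilde\psi^*\,dx=e^{-\sigma f}$. The uniqueness in Lemma~\ref{floq} now shows that $e^{\sigma f}\tilde\psi\tilde\psi^*=\rho(k;q^\sigma)$.

\emph{Step 4: the evolution.} We have $\partial_\sigma(hA^{-1})=B^{-1}fe^{\sigma f}A^{-1}$. By \eqref{xi},
\[
 \partial_\sigma\xi=(\tilde\psi^*|fe^{\sigma f}\tilde\psi)=-\tfrac12\oint_\Gamma f\rho(k;q^\sigma)\,dk .
\]
Apply $-2\px$.
\end{proof}

For $\sigma$ in a given bounded interval, the hypotheses hold for all smooth $q$ that are small in $\FL^{s,p}_0$. If $p<\infty$, the conclusion extends by density to a neighborhood of $0$. Now take $\Gamma=\Gamma_n$ and $f=-i$. Then $h=0$ at $\sigma=2\pi$, and we obtain:

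\begin{cor}\label{per}
Let $p<\infty$. Near $q=0$, the flow of $X_n$ is $2\pi$-periodic.
\end{cor}

\subsection{Zeros}

\begin{prop}\label{zeros}
For any $q\in U_N$ and any polynomial $f$, $D_f$ does not vanish identically on any interval. If $q$ is smooth, each zero of $D_f$ has finite order, equal to $d(d+1)/2$ for some integer $d\ge1$.
\end{prop}

\begin{proof}
Suppose $D_f=0$ on an interval. The family $A_x$ is $C^1$. On a subinterval, $\ker A$ and $\ker A^T$ have constant positive dimension and are spanned by $C^1$ sections. For sections $a$ of $\ker A$ and $b$ of $\ker A^T$,
\[
 0=(b|(Aa)')=(b|\psi)\,(h\psi^*|a).
\]
After shrinking the interval, either $(h\psi^*|\cdot)$ vanishes on $\ker A_x$ for all $x$, or $(\cdot|\psi)$ vanishes on $\ker A_x^T$ for all $x$.

In the first case $A'a=0$, so $a'\in\ker A$ and $(h\psi^*|a')=0$. Differentiating $(h\psi^*|a)=0$ then gives $(h\psi^{*\prime}|a)=0$ almost everywhere. By \eqref{alg}, $[\Lambda,A]a=0$. So for some $x$ the finite dimensional space $\ker A_x\neq0$ is invariant under $\Lambda$. This is impossible, because $\Lambda$ has no eigenvectors. The second case is the same, with $A^T$ in place of $A$.

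Let $q$ be smooth, and suppose that $D_f$ vanishes to infinite order at $x_0$. A Lyapunov--Schmidt reduction replaces $A_x$ by a finite matrix whose determinant has zero Taylor series. Hence $Aa=0$ and $A^Tb=0$ have nonzero solutions in formal power series in $x-x_0$. As $\C[[x-x_0]]$ has no zero divisors, the argument above shows that $\Lambda$ preserves one of the two spaces of formal solutions, say the first. If $a_*$ is the lowest coefficient of $a$, then $\Lambda^ja_*\in\ker A_{x_0}$ for all $j\ge0$. This is again impossible.

So $D_f$ has finite order $\nu\ge1$ at a zero $x_0$. Then $\tilde\psi=A^{-1}\psi$ has a nonzero formal Laurent expansion, say of order $j\in\Z$. Equation \eqref{new} was derived locally in $x$, and its potential is $2\nu(x-x_0)^{-2}+O(1)$. Its leading term gives $j(j-1)=2\nu$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and \ref{wp}}

\begin{proof}[Proof of Theorem~\ref{main}]
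Let $(s,p)$ be basic and $T>0$. Let $\theta_n(t)\in[0,2\pi)$ be $(2\pi n)^3t$ reduced modulo $2\pi$. On $\Gamma_n$, $n>N$, define
\[
 f_t(k)=-i\theta_n(t)-8\pi^3it\big(3n(k-n)^2+(k-n)^3\big).
\]
There is $a=a(T)$, independent of $N$, with $\|f_t\|_\infty<a-2\pi$ for $|t|\le T$. For $q\in V=V_{N,a}$ and $|t|\le T$ set
\begin{equation}\label{tau}
 v(t)=E_{f_t}(q),\qquad\tau(t,\cdot\,;q)=\Ec(v(t))\,D_{-4\pi^3itk^3}(\cdot\,;v(t)),
\end{equation}
where the determinant is taken on $\Xi_N$. The maps $q\mapsto\tau(t,\cdot\,;q)\in\FL^{s+2,p}$ are analytic, are bounded uniformly in $t$, and commute with translations. Also $\tau(0,\cdot\,;q)=\Ec(q)$. By Lemma~\ref{reg}, analyticity and local bounds, uniform in $t$, persist on $V\cap\FL_0^{s+\sigma,p}$ for all $\sigma>0$. This covers every admissible pair. Item (iii) follows from Proposition~\ref{zeros}, because $v(t)$ is smooth if $q$ is. In particular $\tau(t,\cdot\,;q)\ne0$, so $[\tau]$ is defined.

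\emph{Step 1: the equation for $v$.} Let $p<\infty$, let $q\in V$ be smooth, and put $v^M(t)=E_{f_t^M}(q)$. By Corollaries~\ref{E}(ii) and \ref{per}, $E_{f_t^M}$ is unchanged when some $\theta_n$ jumps by $2\pi$. This holds first near $q=0$, and then on $V$ by analyticity. So $v^M$ is continuous in $t$, and by \eqref{split}
\[
 \partial_tv^M=(Z_M-Z_N)(v^M).
\]
By Lemma~\ref{reg}, $v^M(t)$ is bounded in $C^\infty$, uniformly in $M$ and $t$. It converges to $v(t)$ by Corollary~\ref{E}(i). Passing to the limit in the integrated equation with Lemma~\ref{fields}(iii), we obtain
\[
 \partial_tv=-v'''+6vv'-Z_N(v).
\]
By Lemma~\ref{reg}, $Z_N$ and the determinant are analytic at every higher regularity. Hence $v$ and $\tau$ are smooth in $(t,x)$.

\emph{Step 2: the equation for $u$.} Suppose in addition that $q$ is small, depending on $N$ and $T$. By Proposition~\ref{dress}, the flow of $Z_N$ near $0$ is
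\[
 \Psi_t(v)=v-2\px^2\log D_{-4\pi^3itk^3}(\cdot\,;v),\qquad|t|\le T .
\]
As $Z_N$ commutes with $Z_M$, the curve $u^M=\Psi_t(v^M(t))$ solves $\partial_tu^M=Z_M(u^M)$. Letting $M\to\infty$ as in Step 1, we see that $u=\Psi_t(v(t))=-2\px^2\log\tau$ solves \eqref{kdv} on $[-T,T]\times\T$. Since $\tau$ is close to $1$, we also have $[\tau]=[\Ec(u)]$.

For any smooth $q\in V$, the expression $\tau^5(\partial_tu+u'''-6uu')$ is a polynomial in the derivatives of $\tau$. For the datum $\zeta q$ it is analytic in $\zeta$ on the closed unit disc, and it vanishes for small $\zeta$. So it vanishes at $\zeta=1$. This proves (ii).

\emph{Step 3: patching.} Let $\tau$ and $\tilde\tau$ come from two choices of $N$, $T$, and $p<\infty$. For small smooth $q$ we have $[\tau]=[\tilde\tau]$, by Step 2 and Lemma~\ref{uniq}. The identity $\tau(t,x)\tilde\tau(t,y)=\tau(t,y)\tilde\tau(t,x)$ extends by density and analyticity to the intersection of the domains, which is convex. Every $q$ lies in $V_{N,a}$ for large $N$, so $\Tc=[\tau]$ is well defined for $p<\infty$. Continuity of $\tau$ in $t$ holds for smooth $q$. It follows for all $q$ by density, since $\tau$ is locally Lipschitz in $q$ uniformly in $t$.

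If $p=\infty$, choose $p_1<\infty$ with $\FL^{s,\infty}\subset\FL^{-1/2,p_1}$. Take $N$ so large that $q\in V_{N,a}$ in both spaces. Formula \eqref{tau} gives the same function in both. So $\Tc$ is the restriction of the map already constructed. The curve $\tau$ is bounded and continuous in a weaker norm, hence weak* continuous. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wp}]
We may assume $0\in J$. On $J\times\T$, $\tau$ has no zeros for all data near $q$, and its winding number in $x$ is $0$ by continuity in $t$. Analyticity of $\Sc$ follows from Theorem~\ref{main}(i). Moreover $[\tau]=[\Ec(\Sc(t,q))]$, so for $t\in(T_-,T_+)$ and all $x,y$,
\[
 |\tau(t,x)|\ge|\tau(t,y)|\exp(-C\|\Sc(t,q)\|_{H^{-1}}).
\]
Let $T_\pm$ be finite. By Theorem~\ref{main}(iii) we can choose $x,y$ with $\tau(T_\pm,x)=0\ne\tau(T_\pm,y)$. Hence the norm tends to infinity. The claim for smooth data follows from this, Theorem~\ref{main}(ii), and Lemma~\ref{uniq}.
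\end{proof}

\begin{rem}
If $q$ is analytic in a strip $|\Im x|<b$, then $u(t,\cdot)$ is meromorphic in the same strip for every $t$. Indeed, for $b'<b$ the translates $q(\cdot+y)$, $|\Im y|\le b'$, lie in one set $V_{N,a}$, and $y\mapsto\tau(t,0;q(\cdot+y))$ extends $\tau(t,\cdot\,;q)$.
\end{rem}

\section{Generic blow-up}

Let $\mathcal W$ be the set of data $q$ for which there are times $t_-<0<t_+$ at which $\Tc(t_\pm,q)$ has no zeros and has nonzero winding number. By Theorem~\ref{main}(i), $\mathcal W$ is open in each admissible space and in $C_0^\infty$. The winding number is $0$ at $t=0$, so $T_\pm$ are finite on $\mathcal W$. Theorem~\ref{generic} therefore follows from the next result.

\begin{prop}\label{dense}
For every integer $j\ge3$, the smooth elements of $\mathcal W$ are dense in $H_0^j$.
\end{prop}

\subsection{Finite gap potentials}

Let $\lambda_0^+,\lambda_1^\pm,\lambda_2^\pm,\dots$ be the periodic and antiperiodic eigenvalues of $-\px^2+q$. We use three known facts.

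(A) \emph{Adapted Fourier coefficients} (\cite{Po}; see also \cite[Section~2]{KM}). For any $m\ge1$ there is an analytic diffeomorphism $\Omega$ of the ball of radius $m$ in $H_0^j$ onto a set containing the ball of radius $m/2$, with $\|\Omega(q)\|_{H^j}\le2\|q\|_{H^j}$ and the following property for all $n$ beyond a threshold. If $\Omega(q)_{\pm n}=0$, then $\lambda_n^+=\lambda_n^-$ has a two dimensional eigenspace. For real $q$ the converse holds.

For large $g$ let $\Mc$ be the preimage under $\Omega$ of the set of trigonometric polynomials of degree at most $g$ and norm less than $m/2$. It is a connected complex manifold. For $q\in\Mc$, all but the first $g$ Dirichlet eigenvalues $\mu_n(x)$ of $q(\cdot+x)$ equal $\lambda_n^+$. Hence $F=\prod_{n\le g}(\lambda-\mu_n(x))$ solves \eqref{lenard}, and $\rho=F/\int_0^1F\,dx$. So $q$ is a smooth algebro-geometric potential in the sense of \cite[Chapter~1]{GH}, with spectral curve
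\[
 y^2=R(\lambda)=(\lambda-\lambda_0^+)\prod_{n\le g}(\lambda-\lambda_n^-)(\lambda-\lambda_n^+).
\]
The polynomial $R$ depends analytically on $q\in\Mc$. Let $\Mc^*\subset\Mc$ be the set where its roots are simple.

(B) \emph{The Its--Matveev formula} \cite[Chapter~1]{GH}. Let $q\in\Mc^*$. Choose a canonical homology basis of the curve, with period matrix $\mathsf B$ and Riemann theta function $\vartheta$. There are $c\in\C$ and $U,W,Z\in\C^g$ so that $c-2\px^2\log\vartheta(Ux+Wt+Z)$ solves \eqref{kdv} with datum $q$. Up to fixed factors, $U$ and $W$ are the $b$-periods of the normalized differentials with principal parts $d\lambda^{1/2}$ and $d\lambda^{3/2}$ at infinity. They are locally analytic in $q$. The Abel image of the Dirichlet divisor moves with velocity $\pm U$ in $x$. Since $q$ is $1$-periodic, $U\in\Z^g+\mathsf B\Z^g$.

(C) \emph{Frequencies} \cite{KP,Ku}. Let $q$ be real with exactly the first $g$ gaps open, and take $a$-cycles around the gaps. Then, up to a common sign, $U=(1,\dots,g)$ and $2\pi W=(\omega_1,\dots,\omega_g)$. Here $\omega_n$ are the KdV frequencies. They are real analytic functions of the actions $I_1,\dots,I_g$, and $\omega_n=(2\pi n)^3-6I_n+O(|I|^2)$.

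By (A), $\Mc$ contains all small potentials as in (C). So $\Mc^*$ is the complement of a proper analytic subset of $\Mc$, and is connected and dense. On it we define
\[
 \nu(q)=\Im\big(\overline U\cdot Y^{-1}W\big),\qquad Y=\Im\mathsf B .
\]
This is the Riemann form of the Jacobian evaluated on the two flow directions. It does not depend on the homology basis and is real analytic on $\Mc^*$.

\begin{lem}\label{nu}
$\nu\ne0$ on a dense subset of $\Mc^*$.
\end{lem}

\begin{proof}
It suffices to show that $\nu$ does not vanish identically. Take a small potential $q$ as in (C). Near $q$ the lattice vector $U$ is constant and real, so $\nu=U\cdot Y^{-1}\Im W$, and $\Im W(q)=0$. By (C), $dW$ maps the tangent space of the real $g$-gap potentials onto $\R^g$. Choose a vector $\dot q$ in that space with $dW(\dot q)=YU$. The vector $i\dot q$ is tangent to $\Mc$, and $d\nu(i\dot q)=U\cdot U\ne0$.
\end{proof}

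\begin{lem}\label{wind}
If $q\in\Mc^*$ and $\nu(q)\ne0$, then $q\in\mathcal W$.
\end{lem}

\begin{proof}
The group $\mathrm{Sp}(2g,\Z)$ acts transitively on primitive lattice vectors, so we can choose the basis with $U\in\Z^g$. Then $\vartheta(Ux+z)$ is $1$-periodic in $x$, and $c=0$ because $q$ has mean zero. As $q$ is smooth, $\vartheta(Ux+Z)$ has no real zeros. Let $n_0$ be its winding number. By uniqueness of smooth solutions, for small $t$,
\begin{equation}\label{theta}
 \Tc(t,q)=[e_{-n_0}(x)\,\vartheta(Ux+Wt+Z)] .
\end{equation}

We claim that \eqref{theta} holds for all $t$. The differential $dk$ equals $R^{-1/2}d\lambda$ times a polynomial of degree $g$. So $\lambda(k)$ and $\rho=F/\int F\,dx$ extend analytically to all large $k$. Given $T$, take $N$ large. Then $X_{f_t}(q)=0$ by Cauchy's theorem, so $v(t)=q$ in \eqref{tau}, and $\tau$ is the restriction of an entire function of $t$. The identity $\tau(t,x)\tilde\tau(t,y)=\tau(t,y)\tilde\tau(t,x)$, with $\tilde\tau$ the function on the right of \eqref{theta}, thus extends to $[-T,T]$.

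The Jacobian is a compact group. Hence there are $t_l\to+\infty$ and $a_l,b_l\in\Z^g$ with $Wt_l=a_l+\mathsf Bb_l+o(1)$. Recall that
\[
 \vartheta(z+a+\mathsf Bb)=e^{-2\pi ib\cdot z-\pi ib\cdot\mathsf Bb}\,\vartheta(z).
\]
For large $l$, $\Tc(\pm t_l,q)$ therefore has no zeros and has winding number $\mp U\cdot b_l$. Since $b_l=t_lY^{-1}\Im W+o(1)$, we get $U\cdot b_l=\nu(q)t_l+o(1)\ne0$.
\end{proof}

\subsection{Proof of Proposition~\ref{dense}}

Given $q\in H_0^j$, take $m>4\|q\|_{H^j}$ in (A). Truncate the Fourier series of $\Omega(q)$ at order $g$ and apply $\Omega^{-1}$. As $g\to\infty$, this gives elements of the manifolds $\Mc$ which converge to $q$ in $H^j$. By Lemmas~\ref{nu} and \ref{wind}, $\mathcal W\cap\Mc$ is dense in each $\Mc$. \qed

\section{Small data}

We recall the Birkhoff coordinates near the origin \cite{KP,KM2}. There is an analytic diffeomorphism $\Phi\colon q\mapsto z=(z_m)_{m\ne0}$ between complex neighborhoods of $0$ in $L^2_0$ and in the sequence space with norm $\|z\|^2=\sum|m||z_m|^2$. Its differential at $0$ is $z_m=q_m/\sqrt{2\pi|m|}$. Translation by $y$ multiplies $z_m$ by $e_m(y)$. For real data the KdV flow is $z_m(t)=e^{i\omega_mt}z_m$, with $\omega_{-m}=-\omega_m$ depending only on the actions $I_l=z_lz_{-l}$. The sequence $(\omega_m-(2\pi m)^3)_m$ is analytic near $0$ with values in $\ell^\infty$. Thus, uniformly in $m\ge1$,
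\begin{equation}\label{freq}
 \omega_m=(2\pi m)^3-6I_m+O(\|z\|^3).
\end{equation}
After the substitution $\Delta=2\cos\pi k$, the definition of the actions in \cite{KP} reads $I_n=-i\oint_{\Gamma_n}\lambda\,dk$. So $X_n$ is the Hamiltonian vector field of $I_n$. In Birkhoff coordinates its flow $R_\theta$ multiplies $z_{\pm n}$ by $e^{\pm i\theta}$ and fixes the other coordinates.

\begin{proof}[Proof of Theorem~\ref{small}]
Put $\kappa_m=\frac3{\pi m}\Im(\phi_m\phi_{-m})$ for $m\in\Z\setminus\{0\}$. Using the symmetries $u\mapsto\overline u$ and $(t,x)\mapsto(-t,-x)$, we may treat only $T_+$ and assume that $\kappa_n=\kappa$ with $n>0$. As $\kappa_m\to0$, there is $\kappa'\in(0,\kappa)$ with $\kappa_m\le\kappa'$ for all $m\ne n$.

\emph{Step 1: a formula for $\Tc$.} Fix $\delta>0$ so that $\Phi^{-1}$ is defined on the ball $\|z\|<3\delta$ and maps it into $U_1\subset H_0^{-1/2}$. On this ball define, with the determinant taken on $\Gamma_n$,
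\[
 \Theta_\theta(z)=\Ec(\Phi^{-1}z)\,D_{-i\theta}(\cdot\,;\Phi^{-1}z),\qquad\theta\in\C .
\]
By Proposition~\ref{dress} and analyticity in $\theta$, $[\Theta_\theta(z)]=[\Ec(\Phi^{-1}R_\theta z)]$ for $z$ near $0$. Hence, for fixed $t$ and $\theta$,
\begin{equation}\label{cont}
 \Tc(t,\Phi^{-1}z)=[\Theta_\theta(R_{-\theta}z(t))],\qquad z_m(t)=e^{i\omega_m(z)t}z_m,
\end{equation}
first for $z$ near $0$. By analytic continuation, \eqref{cont} holds at a small $z$ whenever $R_{-\theta}(\zeta z)(t)$ stays in the ball for all $\zeta\in[0,1]$.

\emph{Step 2: the $z_n$-axis.} For small $b\in\C$ let $q^b=-2\px^2\log(1+be_n)$. Translation by $y$ multiplies $b$ by $e_n(y)$, and the KdV flow multiplies it by $e^{i(2\pi n)^3t}$. By the first fact, $z_m(q^b)=c_mb^{m/n}$ if $m$ is a positive multiple of $n$, and $z_m(q^b)=0$ otherwise. So all actions vanish, and the second fact forces $c_m=0$ for $m\ne n$. Also $c_n\ne0$. By analytic continuation, for all $\theta$ and all $z$ in the ball on the $z_n$-axis,
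\begin{equation}\label{axis}
 [\Theta_\theta(z)]=[1+e^{i\theta}c_n^{-1}z_ne_n].
\end{equation}

\emph{Step 3: growth of the coordinates.} Let $z=\Phi(\varepsilon\phi)$. By \eqref{freq}, uniformly in $m$ and $\zeta\in[0,1]$,
\[
 |(\zeta z)_m(t)|=\zeta|z_m|\exp\big(t(\zeta^2\varepsilon^2\kappa_m+O(\varepsilon^3))\big).
\]
Since $\phi_n\ne0$, $|z_n|$ is comparable to $\varepsilon$. The time $t_\varepsilon$ defined by $|z_n(t_\varepsilon)|=2|c_n|$ thus satisfies
\[
 t_\varepsilon=\frac{\log(1/\varepsilon)+O(1)}{\kappa\varepsilon^2}.
\]
For $0\le t\le t_\varepsilon$ we have $|(\zeta z)_n(t)|\le(1+o(1))|z_n(t)|$, while the other coordinates together have norm $O(\varepsilon^{1-\kappa'/\kappa})$.

If $0\le t\le t_\varepsilon-C\varepsilon^{-2}$ with $C$ large, then \eqref{cont} applies with $\theta=0$. As $\Theta_0$ has no zeros, $T_+>t_\varepsilon-C\varepsilon^{-2}$.

Now choose $\theta$, independent of $\varepsilon$, with $2\sqrt n\,|c_ne^{-i\theta}|=\delta$. Then \eqref{cont} applies at $t=t_\varepsilon$. The point $R_{-\theta}z(t_\varepsilon)$ is within $o(1)$ of the circle $\|z\|=\delta$ in the $z_n$-axis. On this compact circle, \eqref{axis} equals $[1+be_n]$ with $|b|=2$, which has no zeros and has winding number $n$. The same is therefore true of $\Tc(t_\varepsilon,\varepsilon\phi)$ for small $\varepsilon$. Hence $T_+<t_\varepsilon$.
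\end{proof}

\begin{proof}[Proof of Corollary~\ref{sharp}]
Let $\phi=e_1+ie_{-1}$, $\varepsilon_n=n^{-3/2}\log n$, and $q^{(n)}(x)=n^2\varepsilon_n\phi(nx)$. Then $\|q^{(n)}\|_{s,p}=O(n^{s+1/2}\log n)$. By scaling, uniqueness, and Theorem~\ref{small}, $T_\pm(q^{(n)})=n^{-3}T_\pm(\varepsilon_n\phi)=O(1/\log n)$.
\end{proof}

\appendix
\section{Auxiliaries}

\begin{lem}\label{reg}
Let $V\subset\FL_0^{s,p}$ be open and translation invariant. Consider a family of analytic maps $V\to\FL^{s',p}$ which commute with translations and are locally bounded, uniformly in the family. For any $\sigma>0$, their restrictions $V\cap\FL_0^{s+\sigma,p}\to\FL^{s'+\sigma,p}$ have the same properties.
\end{lem}

\begin{proof}
By iteration we may assume $\sigma<1$. Write $\delta_yq=q(\cdot+y)-q$. For any $y_0>0$, the norm $\|q\|_{s+\sigma,p}$ is equivalent to
\[
 \|q\|_{s,p}+\big\|\,y^{-\sigma}\|\delta_yq\|_{s,p}\big\|_{L^p((0,y_0),\,dy/y)},
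\]
as one checks on each Fourier coefficient. Fix $q^0\in V\cap\FL_0^{s+\sigma,p}$. By Cauchy's estimate, the maps $F$ of the family are uniformly Lipschitz on an $\FL^{s,p}$-ball around $q^0$. This ball contains $q(\cdot+y)$ for all $0\le y\le y_0$ and all $q$ near $q^0$ in $\FL_0^{s+\sigma,p}$, provided $y_0$ is small. Hence $\|\delta_yF(q)\|_{s',p}\le C\|\delta_yq\|_{s,p}$. This gives the local bounds, and analyticity follows.
\end{proof}

\begin{lem}\label{uniq}
Two smooth complex valued solutions of \eqref{kdv} with the same datum of mean zero coincide on their common interval of existence.
\end{lem}

\begin{proof}
Let $u,\tilde u$ be the solutions, $a=3(u+\tilde u)$, and $y_m=e^{-i(2\pi m)^3t}(\px^{-1}(u-\tilde u))_m$. As $a_0=0$, for $m\ne0$,
\[
 \partial_ty_m=2\pi i\sum_{l\ne m}l\,a_{m-l}\,e^{i(2\pi)^3(l^3-m^3)t}\,y_l .
\]
In particular $\|(\partial_ty_l/l)_l\|_{\ell^2}\le C\|y\|_{\ell^2}$. Integrate over $[0,t]$, and integrate by parts in the terms with $|l|>L$, using $|l^3-m^3|\ge\frac34l^2$. This gives
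\[
 \sup_{|t|\le t_0}\|y\|_{\ell^2}\le C(L^{-1}+Lt_0)\sup_{|t|\le t_0}\|y\|_{\ell^2}.
\]
Choosing $L$ large and then $t_0$ small, we get $y=0$ for $|t|\le t_0$. Repeat the argument.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Bi1} B. Birnir, Complex Hill's equation and the complex periodic Korteweg--de Vries equations, Comm. Pure Appl. Math. 39 (1986).
\bibitem{Bi2} B. Birnir, Singularities of the complex Korteweg--de Vries flows, Comm. Pure Appl. Math. 39 (1986).
\bibitem{Bi3} B. Birnir, An example of blow-up, for the complex KdV equation and existence beyond the blow-up, SIAM J. Appl. Math. 47 (1987).
\bibitem{BW} J. Bona, F. Weissler, Blow-up of spatially periodic complex-valued solutions of nonlinear dispersive equations, Indiana Univ. Math. J. 50 (2001).
\bibitem{Bo1} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II, Geom. Funct. Anal. 3 (1993).
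\bibitem{Bo2} J. Bourgain, Periodic Korteweg de Vries equation with measures as initial data, Selecta Math. 3 (1997).
\bibitem{CCR} A. Chapouto, S. Correia, J. P. Ramos, Gauge transform for the Korteweg--de Vries equation and well-posedness below the $H^{-1}$-scale, arXiv:2601.15060.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$, J. Amer. Math. Soc. 16 (2003).
\bibitem{Do} A. Domrin, Meromorphic extension of solutions of soliton equations, Izv. Math. 74 (2010).
\bibitem{GH} F. Gesztesy, H. Holden, Soliton Equations and Their Algebro-Geometric Solutions, Vol. I, Cambridge University Press, 2003.
\bibitem{GN} P. Grinevich, S. Novikov, Singular finite-gap operators and indefinite metric, arXiv:0903.3976.
\bibitem{GO} P. Grinevich, A. Orlov, Virasoro action on Riemann surfaces, Grassmannians, $\det\bar\partial_j$ and Segal--Wilson $\tau$-function, in: Problems of Modern Quantum Field Theory, Springer, 1989.
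\bibitem{KMMT} T. Kappeler, A. Maspero, J. Molnar, P. Topalov, On the convexity of the KdV Hamiltonian, Comm. Math. Phys. 346 (2016).
\bibitem{KM} T. Kappeler, J. Molnar, On the wellposedness of the KdV equation on the space of pseudomeasures, arXiv preprint, October 2016.
\bibitem{KM2} T. Kappeler, J. Molnar, On the wellposedness of the KdV/KdV2 equations and their frequency maps, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{KP} T. Kappeler, J. P\"oschel, KdV \& KAM, Springer, 2003.
\bibitem{KT} T. Kappeler, P. Topalov, Global wellposedness of KdV in $H^{-1}(\T,\R)$, Duke Math. J. 135 (2006).
\bibitem{KPV} C. Kenig, G. Ponce, L. Vega, A bilinear estimate with applications to the KdV equation, J. Amer. Math. Soc. 9 (1996).
\bibitem{KV} R. Killip, M. Vi\c{s}an, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019).
\bibitem{KKZ} X. Kong, S. Kotani, S. Zhang, Global flows for the KdV hierarchy with initial conditions having no restriction on Schr\"odinger spectra, arXiv:2611.29422.
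\bibitem{KK} E. Korotyaev, S. Kuksin, KdV Hamiltonian as function of actions, arXiv:1110.4475.
\bibitem{Ko} S. Kotani, Construction of KdV flow: a unified approach, Peking Math. J. 6 (2023).
\bibitem{Ku} S. Kuksin, Analysis of Hamiltonian PDEs, Oxford University Press, 2000.
\bibitem{Li} Y. C. Li, Simple explicit formulae for finite time blow up solutions to the complex KdV equation, Chaos Solitons Fractals 39 (2009).
\bibitem{Ma} V. Marchenko, Nonlinear Equations and Operator Algebras, Reidel, 1988.
\bibitem{MT} H. McKean, E. Trubowitz, Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points, Comm. Pure Appl. Math. 29 (1976).
\bibitem{MN} K. McLaughlin, P. Nabelek, A Riemann--Hilbert problem approach to periodic infinite gap Hill's operators and the Korteweg--de Vries equation, arXiv:1810.07818.
\bibitem{Po} J. P\"oschel, Hill's potentials in weighted Sobolev spaces and their spectral gaps, Math. Ann. 349 (2011).
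\bibitem{SW} G. Segal, G. Wilson, Loop groups and equations of KdV type, Publ. Math. IH\'ES 61 (1985).
\end{thebibliography}

\end{document}
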